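\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf Personalized Encouragement in Nonparametric Simultaneous Equations and the Benkard--Berry Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In linear simultaneous equations, exclusion restrictions and a rank condition identify the structure. Brown (1983) and Roehrig (1988) claimed an extension to nonlinear systems. Benkard and Berry (2006) refuted the lemma behind both proofs and conjectured that exclusion restrictions might still rescue the main conclusions. Later results have relied on an index structure, triangularity, or completeness. This paper proves the conjecture for generic error densities and shows that it fails for some others. The key idea is personalized encouragement, introduced by Kang and Imbens (2016) to reduce the number of compliance types in network experiments. We show that if every equation excludes one relevant instrument, then, for a generic error density, the Brown--Roehrig lemma holds for all smooth structural functions and the classical rank condition gives global identification. The instruments may vary over an arbitrarily small box. The conclusion fails if a single equation contains all the instruments. In the additive index model, we also show that three values per instrument generically suffice for identification and two never do.
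\end{abstract}

\section{Introduction}

\subsection{Motivation: Identification in Simultaneous Systems}
Many outcomes in the social sciences are determined jointly. In a market, quantity $Q$ and price $P$ solve a demand equation and a supply equation,
\begin{equation}\label{eq:market}
Q=\mu_1(P,Z_1,U_1),\qquad P=\mu_2(Q,Z_2,U_2),
\end{equation}
where $Z_1$ shifts demand, $Z_2$ shifts cost, and the errors $U_1,U_2$ are unobserved and possibly dependent. In a classroom, each student's effort responds to the effort of the others, to an incentive offered to that student, and to an unobserved taste that may be correlated across students. Separating the response to peers from correlated tastes is part of the reflection problem of \citet{manski1993}.

When the equations are linear, the solution is classical. An equation is identified if the variables excluded from it move the other equations in enough directions \citep{koopmans1950}. Economic theory often supplies the exclusions, but it rarely supplies linearity. It is therefore natural to ask whether a system such as \eqref{eq:market} is identified when we know only that it is smooth and invertible, that the exclusions hold, and that the instruments are independent of the errors.

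\subsection{Prior Work}
\citet{brown1983} and \citet{roehrig1988} gave an affirmative answer. Their arguments use a lemma which asserts that the errors of two observationally equivalent systems are related by a transformation free of the instruments. \citet{benkard2006} showed that this lemma is false, and that even the reduced form is not identified under the assumptions of those papers. They ended with the conjecture that classical exclusion restrictions might recover some of the key implications of the theorems.

Subsequent work has obtained identification by adding structure of three kinds. First, \citet{matzkin2008} gave a correct characterization of observational equivalence and applied it to systems in which each error enters through an additive index with its own instrument; see also \citet{matzkin2015}. The most general results we know for this model are those of \citet{berry2018}. They allow the instruments to have an arbitrarily small open support, under a condition on the error density that they show to be generic. The index is a substantial restriction, since it makes each instrument a perfect substitute for the corresponding error. Second, one can treat one equation at a time and assume a completeness condition \citep{newey2003,chernozhukov2005,chernozhukov2007}. Such conditions restrict the distribution of the endogenous variables. Completeness is generic in a suitable sense \citep{andrews2017}, but in nonseparable models injectivity of the linearized problem leads only to local identification, and only under further restrictions \citep{chen2014}. Third, one can remove the feedback and assume a triangular system \citep{chesher2003,imbens2009}, in which case even discrete instruments can suffice \citep{dhaultfoeuille2015,torgovitsky2015}. To our knowledge, the conjecture has remained open without such additions, even for \eqref{eq:market}.

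Our approach comes from the study of non-compliance under interference. \citet{kang2016} observed that when each person's take-up may depend on everyone's encouragement, the compliance types are too numerous to work with. They proposed personalized encouragement, under which take-up depends only on one's own encouragement. A person's type is then a function of one variable, although the experiment has a cell for every combination of encouragements. They used this to identify local average direct and peer effects, and \citet{ditraglia2023} used a similar restriction in randomized saturation designs. Neither paper studies the identification of simultaneous equations.

\subsection{Our Contribution}
We impose personalization on the structural equations instead of on take-up. Consider a factorial grid with $m$ levels for each of $n$ encouragements. If each equation sees only its own encouragement, the local behavior of the true system and of any rival on this grid is described by $O(m)$ numbers. If the two systems disagree about causal effects, observational equivalence imposes one restriction on the error density in each of the $m^n$ cells. For large $m$, a generic density cannot satisfy so many restrictions with so few free numbers. The same count works whenever each equation ignores at least one instrument.

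This leads to three results. First, for a generic error density, the Brown--Roehrig lemma is true and the classical rank condition identifies the structure (Theorems \ref{thm:generic}--\ref{thm:rank}). A single generic set of densities serves for all structural functions and all open boxes of instrument values. Second, neither the exclusions nor the genericity can be dropped (Theorem \ref{thm:sharp}). Benkard and Berry stated their conjecture informally, and these two results are the sense in which we settle it. Third, in the index model of \citet{matzkin2008} and \citet{berry2018}, we replace continuous instruments by discrete ones and determine exactly which factorial designs generically identify the model (Theorem \ref{thm:discrete}).

Several tools are borrowed. Lemma \ref{lem:cell} is a form of the characterization in \citet{matzkin2008}. Counting parameters to show that a typical function is not built from functions of fewer variables is an old idea, associated with the thirteenth problem of \citet{hilbert1902}. Lemma \ref{lem:count} is the elementary case of parametric transversality, and our notion of genericity is in the spirit of \citet{hunt1992} and \citet{berry2018}. The passage from Theorem \ref{thm:itt} to Theorem \ref{thm:rank} is the valid part of the argument of Brown and Roehrig.

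\section{Personalized Encouragement in Simultaneous Systems}

\subsection{Notation, Structures, and Potential Outcomes}
A unit is a market or a peer group. It has $n\ge2$ endogenous variables $Y\in\R^n$, errors $U\in\R^n$, and instruments $Z\in\cZ\subset\R^K$. Until Section \ref{sec:discrete}, $\cZ$ is a product of nonempty open intervals, which may be arbitrarily short, and $Z$ has a positive density on $\cZ$. Throughout, $Z$ is independent of $U$. We write the system as
\begin{equation}\label{eq:system}
U_j=r_j(Y,Z),\qquad j=1,\dots,n.
\end{equation}
An equation $Y_j=\mu_j(Y_{-j},Z,U_j)$ that is strictly increasing in $U_j$ takes this form after inversion.

A \emph{structure} is a pair $(r,f)$ with the following properties. The map $r:\R^n\times\cZ\to\R^n$ is $C^2$, the map $r(\cdot,z)$ is a diffeomorphism of $\R^n$ for each $z$, and the density $f$ of $U$ is positive and $C^1$. Let $s(\cdot,z)$ be the inverse of $r(\cdot,z)$. By the implicit function theorem, $s$ is jointly $C^2$. The potential outcome of the unit under instrument value $z$ is $Y(z)=s(U,z)$, and its density is
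\begin{equation}\label{eq:density}
p(y\mid z)=f(r(y,z))\,\lvert\det\partial_y r(y,z)\rvert.
\end{equation}
The function $p$ is continuous, so the joint distribution of $(Y,Z)$ determines it on all of $\R^n\times\cZ$.

\subsection{Observational Equivalence}
Two structures $(r,f)$ and $(\tilde r,\tilde f)$ are \emph{observationally equivalent} if they give the same function $p$. One source of equivalence is a change of names for the errors. We call $(\tilde r,\tilde f)$ a \emph{relabeling} of $(r,f)$ if there is a $C^2$ diffeomorphism $H$ of $\R^n$ such that
\begin{equation}\label{eq:relabel}
\tilde r(y,z)=H(r(y,z))\quad\text{for all }(y,z),
\end{equation}
and $\tilde f$ is the density of $H(U)$.

The Brown--Roehrig lemma amounts to the claim that every equivalent structure is a relabeling. The counterexample of \citet{benkard2006} takes $U$ standard normal and rotates it through an angle that depends on $Z$. The rotated error is still independent of $Z$, but it is not a function of $U$.

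\subsection{Protocol for a Personalized Design}\label{sec:protocol}
Our leading case is the following experiment, in which $K=n$ and each equation describes one member of a group.
\begin{enumerate}
\item For each member $j$, choose an open interval of encouragement levels, such as the size of a bonus. Let $\cZ$ be the product of these intervals.
\item In each group, draw $Z$ from a positive density on $\cZ$, independently of $U$.
\item Deliver $Z_j$ so that it enters only the equation of member $j$,
\begin{equation}\label{eq:personal}
r_j(y,z)=r_j(y,z_j),
\end{equation}
and so that it matters there,
\begin{equation}\label{eq:effect}
\partial r_j/\partial z_j\neq0\quad\text{on a dense subset of }\R^n\times\cZ.
\end{equation}
\item Record the equilibrium outcome $Y$.
\end{enumerate}
Condition \eqref{eq:personal} is the analogue of the restriction in \citet{kang2016}, applied to a member's response function. The realized action $Y_j$ still depends on all the encouragements, because members react to one another. The market \eqref{eq:market} satisfies \eqref{eq:personal}, with buyers and sellers as the two members.

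\section{Causal Assumptions}

\subsection{Unit-Level Intent-to-Treat Effects and Structural Effects}
We consider two estimands. For a unit observed at $(y,z)$, the \emph{unit-level intent-to-treat effect} of moving the instruments to $z'$ is
\[
ITT(y,z,z')=s(r(y,z),z')-y.
\]
Randomization identifies the average of this effect. The effect itself describes how potential outcomes are matched across values of $z$, and it is unchanged by relabeling.

The second estimand is the structural equation. We say that \emph{equation $j$ is identified} if every equivalent structure in the model has $\tilde r_j=H_j\circ r_j$ for some diffeomorphism $H_j$ of $\R$. This is the most that can be asked, since the scale of $U_j$ is arbitrary. It determines the level sets of $r_j$, which in \eqref{eq:market} are the demand or supply curves of the individual markets. In a peer group, it determines the endogenous peer effect $-(\partial r_j/\partial y_i)/(\partial r_j/\partial y_j)$ of member $i$ on member $j$ wherever this is defined.

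\subsection{Exclusion Restriction and Relevance}
The model specifies, for each $j$, a set $E_j$ of variables among $y_1,\dots,y_n,z_1,\dots,z_K$. A structure is \emph{in the model} if, for each $j$, the function $r_j$ does not depend on the variables in $E_j$. We need only a weak form of personalization.

\begin{assumption}[Exclusion]\label{as:excl}
For each $j$, the set $E_j$ contains an instrument $z_{e(j)}$.
\end{assumption}

We fix such a choice and number the instruments so that $\{e(1),\dots,e(n)\}=\{1,\dots,L\}$. Any remaining instruments may enter every equation.

\begin{assumption}[Relevance]\label{as:rel}
For each $l\le L$, the true structure has $\partial r/\partial z_l\ne0$ on a dense subset of $\R^n\times\cZ$.
\end{assumption}

Assumption \ref{as:rel} asks that each of these instruments move some equation. It places no restriction on signs, and we do not impose it on rival structures.

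\subsection{General Position}\label{sec:gp}
Our last assumption concerns the error density alone. To state it, we first describe what observational equivalence requires at a single point. Given two structures and an index $k\le K$, put $A=\partial_yr$ and $\tilde A=\partial_y\tilde r$, and define
\[
\xi_k=\frac{\partial}{\partial z_k}+\sum_{i=1}^n v_i\frac{\partial}{\partial y_i},\qquad v=-\tilde A^{-1}\frac{\partial\tilde r}{\partial z_k}.
\]
The operator $\xi_k$ differentiates along the path that a unit would follow, according to the rival, as $z_k$ increases. Let
\begin{equation}\label{eq:ab}
a_k=\xi_kr\in\R^n,\qquad b_k=\tr(\tilde A^{-1}\xi_k\tilde A)-\tr(A^{-1}\xi_kA)\in\R,
\end{equation}
where $\xi_k$ acts entry by entry. The vector $a_k$ is zero exactly when the two structures agree about the marginal effect of $z_k$ on $Y$.

\begin{lemma}\label{lem:cell}
If $(r,f)$ and $(\tilde r,\tilde f)$ are observationally equivalent, then $a_k\cdot(\nabla\log f)(r)=b_k$ at every $(y,z)$ and for every $k$.
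\end{lemma}

The \emph{type} $t_j$ of equation $j$ at $(y,z)$ is the list of the values and the first and second partial derivatives of $r_j$ and $\tilde r_j$ at that point. It is a vector in $\R^{2q}$, where $q=\binom{n+K+2}{2}$. Types play the part that compliance classes play in an encouragement design. For $t=(t_1,\dots,t_n)$, let $u(t)\in\R^n$ collect the entries that record the values of $r_1,\dots,r_n$. By \eqref{eq:ab}, $a_k$ and $b_k$ are fixed rational functions of $t$, defined wherever $\det A\,\det\tilde A\ne0$. We write them as $a_k(t)$ and $b_k(t)$, and we use these functions for arbitrary $t\in\R^{2nq}$ with nonzero determinants.

Now set
\[
m=2nq+1,\qquad N=m^L,
\]
and call the $N$ elements $c$ of $\{1,\dots,m\}^L$ \emph{cells}. A \emph{personalized table} assigns to each cell a vector $t(c)=(t_1(c),\dots,t_n(c))\in\R^{2nq}$ in such a way that $t_j(c)$ does not depend on the coordinate $c_{e(j)}$. Personalized tables form a vector space of dimension
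\begin{equation}\label{eq:count}
d=2nq\,m^{L-1}<N.
\end{equation}
Let $\Omega_k$ be the set of personalized tables for which $\det A\,\det\tilde A\neq0$ and $a_k\ne0$ in every cell, and the $N$ points $u(t(c))$ are distinct. This is an open subset of $\R^d$. A positive $C^2$ density $f$ is \emph{in general position} if there is no $k$ and no table in $\Omega_k$ such that
\begin{equation}\label{eq:table}
a_k(t(c))\cdot(\nabla\log f)\bigl(u(t(c))\bigr)=b_k(t(c))\qquad\text{for every cell }c.
\end{equation}

\begin{assumption}[General Position]\label{as:gp}
The true error density is in general position.
\end{assumption}

The definition involves only $f$, the dimensions, and the indices $e(j)$. It does not involve $r$ or $\cZ$. By \eqref{eq:count}, it asks that a system with more equations than unknowns have no solution.

Theorem \ref{thm:generic} shows that this is the typical case. Consider a family of densities $f_\theta\propto\exp\varphi_\theta$, where $\theta$ ranges over an open subset of a Euclidean space and $\varphi_\theta(u)$ is $C^2$ in $(\theta,u)$. For a positive integer $I$, call the family \emph{$I$-flexible} if, for any distinct points $u^1,\dots,u^I$, the map
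\[
\theta\mapsto\bigl(\varphi_\theta(u^i),\nabla\varphi_\theta(u^i)\bigr)_{i\le I}
\]
has a surjective derivative at every $\theta$.

\begin{theorem}[General Position Is Generic]\label{thm:generic}
\leavevmode
\begin{enumerate}
\item[(a)] In every $N$-flexible family, $f_\theta$ is in general position for Lebesgue-almost every $\theta$.
\item[(b)] Let $P_\theta$ be the general polynomial of degree at most $2I-1$ in $n$ variables, with coefficient vector $\theta$. The following families are $I$-flexible:
\begin{enumerate}
\item[(i)] the tilts $f_\theta(u)\propto f_0(u)\exp P_\theta(\arctan u_1,\dots,\arctan u_n)$ of any positive $C^2$ density $f_0$;
\item[(ii)] the normal mixtures $f_\theta(u)\propto\sum_\alpha\theta_\alpha\exp(-|u-\alpha|^2/2)$, where $\alpha\in\{0,\dots,2I-1\}^n$ and $\theta_\alpha>0$;
\item[(iii)] the densities $f_\theta(u)\propto\exp(P_\theta(u)-|u|^{2I})$.
\end{enumerate}
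\item[(c)] The densities in general position form a dense $G_\delta$ subset of the positive $C^2$ densities, under uniform convergence of $\log f$ and its first two derivatives.
\item[(d)] In family (iii) with $I=N$, the density $f_\theta$ is in general position whenever the coordinates of $\theta$ are algebraically independent over $\mathbb Q$.
\end{enumerate}
\end{theorem}

Thus an arbitrarily small random tilt of any positive $C^2$ density satisfies Assumption \ref{as:gp} with probability one. Part (d) gives explicit examples, since the numbers $e^{\sqrt2},e^{\sqrt3},e^{\sqrt5},\dots$, indexed by the primes, are algebraically independent by the Lindemann--Weierstrass theorem. The value of $N$ is large, and we have not tried to reduce it.

\section{Identification of Simultaneous Systems}
Section \ref{sec:main} contains the main results. Section \ref{sec:sharp} shows what goes wrong without the assumptions, and Section \ref{sec:discrete} turns to discrete encouragements.

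\subsection{Identification of Unit-Level Effects and Structural Equations}\label{sec:main}
First, Theorem \ref{thm:itt} restores the Brown--Roehrig lemma.

\begin{theorem}[Identification of Unit-Level $ITT$]\label{thm:itt}
Let $(r,f)$ be a structure in the model, and let Assumptions \ref{as:excl}--\ref{as:gp} hold. A structure in the model is observationally equivalent to $(r,f)$ if and only if it is a relabeling of $(r,f)$. In particular, $ITT(y,z,z')$ is identified for all $y\in\R^n$ and $z,z'\in\cZ$.
\end{theorem}

Theorem \ref{thm:itt} describes the identified set exactly. It consists of the relabelings that respect the exclusions, just as the identified set of a linear system consists of the linear recombinations of equations that respect them. The result is global, since a rival need not be close to the truth. The rival's density also need not be in general position. One consequence is that the joint distribution of the potential outcomes $\{Y(z):z\in\cZ\}$ is identified, although each unit is seen under one value of $z$ and its unobserved heterogeneity has $n$ dimensions.

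Second, Theorem \ref{thm:rank} shows that the classical rank condition applies. Let $\partial r/\partial E_j$ be the matrix whose columns are the derivatives of $r$ with respect to the variables, endogenous or exogenous, that are excluded from equation $j$.

\begin{theorem}[Identification under the Rank Condition]\label{thm:rank}
Under the conditions of Theorem \ref{thm:itt}, equation $j$ is identified if
\begin{equation}\label{eq:rank}
\operatorname{rank}\,\frac{\partial r}{\partial E_j}=n-1\quad\text{on a dense subset of }\R^n\times\cZ.
\end{equation}
\end{theorem}

For linear $r$, condition \eqref{eq:rank} is the textbook rank condition. In a personalized design it holds automatically.

\begin{corollary}[Identification in Personalized Designs]\label{cor:personal}
Let the model be \eqref{eq:personal}, with any choice of $e(j)\ne j$. If the true structure satisfies \eqref{eq:effect} and its error density is in general position, then all $n$ equations are identified.
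\end{corollary}

In particular, for a generic error density, one demand shifter and one cost shifter identify both curves in \eqref{eq:market}. Apart from the regularity required of a structure, the shifters may interact with prices, quantities, and errors in any way.

The corollary also covers systems in which the usual completeness condition fails. Let $n=2$ and $\cZ=(-1,1)^2$, and let $f$ be a normal mixture in general position. Let $f^\circ$ be a smooth positive density on $\R$ that is constant on $[-2,2]$, and let $\kappa_j$ be the increasing map that carries $f^\circ$ to the $j$th marginal of $f$. Corollary \ref{cor:personal} applies to $r_j=\kappa_j(y_j-z_j)$. Here $Y_2-Z_2$ is independent of $Z$ and has density $f^\circ$. Hence $E[\delta(Y_2)\mid Z]=0$ for every bounded $\delta$ that is supported in $[-1,1]$ and integrates to zero.

\subsection{Necessity of the Assumptions}\label{sec:sharp}
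In a linear system, the rank condition for one equation is enough, whatever the other equations contain and whatever the error distribution is. Theorem \ref{thm:sharp} shows that neither feature carries over.

\begin{theorem}[Failures of Identification]\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose that the sets $E_j$ contain only instruments and that $E_n$ is empty. For every finite mixture $f$ of nondegenerate normal densities, there is a structure $(r,f)$ in the model such that each $\partial r/\partial z_k$ is nonzero on a dense set and $ITT$ is not identified. If $n=2$ and $E_1$ is nonempty, equation 1 of this structure satisfies \eqref{eq:rank} and is not identified.
\item[(b)] Let the model be \eqref{eq:personal}, with $\cZ=(-1,1)^n$. For every product $f$ of smooth positive univariate densities, there is a structure $(r,f)$ that satisfies \eqref{eq:effect} and whose first equation is not identified.
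\end{enumerate}
\end{theorem}

Part (a) applies to every member of the mixture family in Theorem \ref{thm:generic}. So, among models that exclude only instruments, Assumption \ref{as:excl} is necessary as well as sufficient for a generic result of the form of Theorem \ref{thm:itt}. In the market example, a cost shifter alone need not identify demand. Adding a demand shifter that is excluded from supply repairs this.

Part (b) shows that the conjecture is false if it is read as a claim about every error density. Independent errors, including independent normal errors, are true exceptions. The dependence among the errors is what Theorem \ref{thm:itt} exploits.

\subsection{Identification with Discrete Encouragements}\label{sec:discrete}
Experiments usually have only a few arms. Suppose now that $\cZ=\{0,\dots,M-1\}^n$, with every cell having positive probability, and consider the index model
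\begin{equation}\label{eq:index}
r_j(y,z)=h_j(y)-g_j(z_j),\qquad g_j(0)=0.
\end{equation}
Here $h$ is an unknown $C^2$ diffeomorphism of $\R^n$, and the functions $g_j$ and the density $f$ are also unknown. Rivals have the same form. This is the model of \citet{berry2018} with discrete instruments. We call $g_j$ \emph{arithmetic} if all its values are integer multiples of a single positive number.

\begin{theorem}[Identification with Finitely Many Arms]\label{thm:discrete}
Suppose that $M^{n-1}\ge n+1$. Fix injective functions $g_1,\dots,g_n$ and a $(2n+2)$-flexible family $f_\theta$. For almost every $\theta$ and for every $h$, the following hold in the model \eqref{eq:index}.
\begin{enumerate}
\item[(a)] The effect $ITT(y,z,z')$ is identified for all $y,z,z'$.
\item[(b)] All $n$ equations are identified if and only if no $g_j$ is arithmetic. In that case, every equivalent structure has $\tilde h_j=\beta_jh_j+\alpha_j$ and $\tilde g_j=\beta_jg_j$ for some constants $\alpha_j$ and $\beta_j\ne0$.
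\end{enumerate}
The ``only if'' statement in (b) holds for every $M\ge2$ and every error density.
\end{theorem}

The condition on $M$ holds for all $n\ge2$ when $M\ge3$. With $M=3$, the function $g_j$ is arithmetic only if $g_j(2)/g_j(1)$ is rational. Three arms per member therefore identify the system generically. Two arms never do, but in groups of three or more they still generically identify every unit-level intent-to-treat effect. The use of a dense group of shifts in part (b) follows the approach of \citet{dhaultfoeuille2015} for triangular systems. There the shifts are obtained by matching quantiles of a scalar variable. That device is unavailable in a simultaneous system, and we recover the shifts from the encouragements of a member's peers.

\section{Discussion}
We have shown that exclusion restrictions identify nonparametric simultaneous equations for generic error densities, without an index, a triangular ordering, or a completeness assumption. The argument rests on the economy that personalized encouragement brings: the number of cells in a factorial design grows faster than the number of response types.

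Three questions remain. Assumption \ref{as:gp} is hard to check for a given density, and with an exceptional density many particular systems may still be identified; the explicit conditions of \citet{matzkin2008} and \citet{berry2018} remain useful in such cases. We do not know whether discrete instruments suffice without the index structure. Finally, our results concern identification only. The examples in Theorem \ref{thm:sharp}(b) suggest that estimation can be difficult when the errors are nearly independent, and we have not studied rates of convergence.

\section{Appendix}
We use the following standard fact twice.

\begin{lemma}\label{lem:count}
Let $O\subset\R^{d'}\times\R^P$ be open, and let $\Phi:O\to\R^{N'}$ be $C^1$, with $d'<N'$. Suppose that $\partial_\theta\Phi(x,\theta)$ is surjective at every $(x,\theta)\in O$. Then the set of $\theta$ for which $\Phi(x,\theta)=0$ has a solution is Lebesgue null.
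\end{lemma}

\begin{proof}
By the implicit function theorem, the zero set of $\Phi$ is empty or is a $C^1$ manifold of dimension $d'+P-N'<P$. It is covered by countably many charts. Its projection on $\R^P$ is therefore a countable union of locally Lipschitz images of subsets of a Euclidean space of dimension less than $P$. Each such image is null.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cell}]
By \eqref{eq:density}, observational equivalence gives
\[
\log f(r)+\log\lvert\det A\rvert=\log\tilde f(\tilde r)+\log\lvert\det\tilde A\rvert
\]
on $\R^n\times\cZ$, and every term is $C^1$. Apply $\xi_k$ to both sides. We have $\xi_k\tilde r=\partial\tilde r/\partial z_k+\tilde Av=0$, so the term involving $\tilde f$ vanishes. By Jacobi's formula, $\xi_k\log\lvert\det A\rvert=\tr(A^{-1}\xi_kA)$, and likewise for $\tilde A$. Hence
\[
a_k\cdot(\nabla\log f)(r)+\tr(A^{-1}\xi_kA)=\tr(\tilde A^{-1}\xi_k\tilde A).\qedhere
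\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
(a) Fix $k$. For a table $T=(t(c))_c\in\Omega_k$, define
\[
\Phi_c(T,\theta)=a_k(t(c))\cdot\nabla\varphi_\theta\bigl(u(t(c))\bigr)-b_k(t(c)).
\]
The map $\Phi=(\Phi_c)_c$ is $C^1$ and takes values in $\R^N$. The $N$ points $u(t(c))$ are distinct. By flexibility, a change in $\theta$ can move the $N$ gradients at these points in any prescribed directions, to first order. Each $a_k(t(c))$ is nonzero, so $\partial_\theta\Phi$ is surjective. By \eqref{eq:count} and Lemma \ref{lem:count}, the set of $\theta$ for which \eqref{eq:table} has a solution in $\Omega_k$ is null. The union of these sets over $k\le K$ is also null.

(b) Polynomials of degree at most $2I-1$ can take any prescribed values and gradients at $I$ distinct points $x^1,\dots,x^I$. To see this, choose a linear form $\ell$ that separates the points, and consider
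\[
\lambda(x)\prod_{i'\neq i}\bigl(\ell(x)-\ell(x^{i'})\bigr)^2
\]
with $\lambda$ affine. This polynomial vanishes, together with its gradient, at each $x^{i'}$ with $i'\ne i$. Its value and gradient at $x^i$ can be set freely through $\lambda$. Summing over $i$ proves the claim.

The same interpolation property holds after composition with a smooth injective change of coordinates that has an invertible derivative, and after multiplication by a smooth positive function. In families (i) and (iii), the directional derivatives of $\varphi_\theta$ with respect to $\theta$ are all the polynomials of degree at most $2I-1$ in $(\arctan u_j)_j$ and in $u$, respectively. In family (ii), take $\varphi_\theta$ to be the logarithm of the displayed sum. Its derivative with respect to $\theta_\alpha$ is
\[
\exp\bigl(-\varphi_\theta(u)-|u|^2/2\bigr)\,e^{-|\alpha|^2/2}\prod_j(e^{u_j})^{\alpha_j}.
\]
The directional derivatives thus include a fixed smooth positive function times any polynomial of degree at most $2I-1$ in $(e^{u_j})_j$. All three families are therefore $I$-flexible.

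(c) Each $\Omega_k$ is a countable union of compact sets. For a compact $C\subset\Omega_k$, the densities for which \eqref{eq:table} has a solution in $C$ form a closed set, because we can pass to a convergent subsequence of solutions. The densities in general position therefore form a $G_\delta$ set. In family (i) with $I=N$, we have $f_\theta\to f_0$ in the stated topology as $\theta\to0$. By (a), we can let $\theta\to0$ through densities in general position. Since $f_0$ is arbitrary, the set is dense.

(d) In family (iii), $\nabla\varphi_\theta(u)$ is a polynomial in $(\theta,u)$ with rational coefficients, and $a_k$ and $b_k$ are rational functions with rational coefficients. Let $B$ be the set of $\theta$ for which $f_\theta$ is not in general position. By the Tarski--Seidenberg theorem, membership in $B$ is determined by the signs of finitely many nonzero polynomials in $\theta$ with rational coefficients. If the coordinates of $\theta$ are algebraically independent, none of these polynomials vanishes at $\theta$. If such a $\theta$ belonged to $B$, then so would a neighborhood of it, contrary to (a).
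\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:itt}]
A relabeling has $\tilde s(H(U),z)=s(U,z)$. It is therefore observationally equivalent to $(r,f)$ and has the same $ITT$.

Conversely, let $(\tilde r,\tilde f)$ be an equivalent structure in the model. We claim that $a_k$ vanishes identically for every $k$. Suppose instead that $a_k\ne0$ at some point, and hence on a nonempty open set.

\emph{Step 1: choosing a box.} By Assumption \ref{as:rel}, each set $\{\partial r/\partial z_l\neq0\}$ with $l\le L$ is open and dense. So there is a point $(y,z^\circ)$ at which $a_k$ and all $L$ of these derivatives are nonzero. Choose $\lambda\in\R^n$ orthogonal to none of the $L$ derivatives. Keep $y$ fixed, and put $\eta(z)=\lambda\cdot r(y,z)$. By continuity, there is an open box $B\subset\cZ$ containing $z^\circ$ on which $a_k(y,\cdot)\ne0$ and $\eta$ is strictly monotone in each of $z_1,\dots,z_L$.

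\emph{Step 2: choosing a factorial grid.} For each $l\le L$, draw $m$ levels $\zeta_{l,1},\dots,\zeta_{l,m}$ uniformly from the $l$th side of $B$, with all draws independent. For a cell $c$, let
\[
z(c)=(\zeta_{1,c_1},\dots,\zeta_{L,c_L},z^\circ_{L+1},\dots,z^\circ_K)\in B.
\]
Take two distinct cells $c$ and $c'$, and an index $l$ with $c_l\ne c'_l$. Condition on all the levels except $\zeta_{l,c_l}$. Then $\eta(z(c'))$ is fixed, while $\eta(z(c))$ is strictly monotone in $\zeta_{l,c_l}$. The two values therefore coincide with probability zero. There are finitely many pairs of cells, so we can fix levels for which the $N$ points $r(y,z(c))$ are distinct.

\emph{Step 3: forming the table.} Let $t_j(c)$ be the type of equation $j$ at $(y,z(c))$. By Assumption \ref{as:excl}, neither $r_j$ nor $\tilde r_j$ depends on $z_{e(j)}$, and so neither do their derivatives. Thus $t_j(c)$ does not depend on $c_{e(j)}$, and the table is personalized. Its determinants are nonzero because $r(\cdot,z)$ and $\tilde r(\cdot,z)$ are diffeomorphisms. By Steps 1 and 2, it lies in $\Omega_k$. By Lemma \ref{lem:cell}, it satisfies \eqref{eq:table}. This contradicts Assumption \ref{as:gp} and proves the claim.

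\emph{Step 4: the relabeling.} Define $G(w,z)=r(\tilde s(w,z),z)$. Differentiating $\tilde r(\tilde s(w,z),z)=w$ gives $\partial\tilde s/\partial z_k=-\tilde A^{-1}\partial\tilde r/\partial z_k$. Hence
\[
\frac{\partial G}{\partial z_k}(w,z)=a_k(\tilde s(w,z),z)=0\qquad\text{for all }k.
\]
Since $\cZ$ is connected, $G$ does not depend on $z$. It is a composition of two $C^2$ diffeomorphisms, and $r=G\circ\tilde r$. So \eqref{eq:relabel} holds with $H=G^{-1}$. Finally, both structures give the same law to $Y(z)$, so $\tilde f$ is the density of $\tilde r(Y(z),z)=H(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank} and Corollary \ref{cor:personal}]
By Theorem \ref{thm:itt}, an equivalent structure in the model has $\tilde r=H\circ r$. Since $\tilde r_j$ does not depend on the variables in $E_j$,
\[
\nabla H_j(r(y,z))^{\top}\,\frac{\partial r}{\partial E_j}(y,z)=0.
\]
The $j$th row of $\partial r/\partial E_j$ is zero. Wherever this matrix has rank $n-1$, its columns therefore span the hyperplane $\{u:u_j=0\}$, and so $\partial H_j/\partial u_i=0$ at $r(y,z)$ for all $i\ne j$. The map $r$ is continuous and onto, so it takes dense sets to dense sets. By continuity, $\partial H_j/\partial u_i=0$ everywhere for $i\neq j$. Thus $H_j$ is a function of $u_j$ alone. It is onto and has a nonvanishing derivative because $H$ is a diffeomorphism. This proves the theorem.

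For the corollary, $E_j=\{z_k:k\ne j\}$, so Assumption \ref{as:excl} holds. The vector $\partial r/\partial z_k$ is $\partial r_k/\partial z_k$ times the $k$th coordinate vector. By \eqref{eq:effect}, all $n$ of these multipliers are nonzero on an open dense set. This gives Assumption \ref{as:rel}, and it gives \eqref{eq:rank} for every $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(a) Let $R$ be the transformation of \citet{rosenblatt1952}, followed by the standard normal quantile function in each coordinate. That is, $R_j(u)$ is the normal quantile of the conditional distribution function of $U_j$ given $U_1,\dots,U_{j-1}$, evaluated at $u$. For a normal mixture, $R$ is a smooth diffeomorphism and $R(U)$ is standard normal. The $j$th coordinates of $R$ and of $R^{-1}$ depend only on the first $j$ arguments. Put $\rho=\tanh(z_1+\dots+z_K)$ and
\[
r(y,z)=R^{-1}\Bigl(y_1,\dots,y_{n-1},\frac{y_n-\rho y_{n-1}}{\sqrt{1-\rho^2}}\Bigr).
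\]
The first $n-1$ equations are free of $z$, so this structure is in the model. The derivative of the last argument with respect to $\rho$ is $(\rho y_n-y_{n-1})(1-\rho^2)^{-3/2}$. Hence each $\partial r/\partial z_k$ is nonzero on a dense set.

The vector $Y(z)$ is centered normal with unit variances. Its last two coordinates have correlation $\rho$, and all other correlations are zero. Its law is therefore invariant under the map $\Pi$ that exchanges the last two coordinates. So $\tilde r(y,z)=r(\Pi y,z)$ and $\tilde f=f$ define an equivalent structure in the model. The instruments move only $Y_n$ under $r$, and only $Y_{n-1}$ under $\tilde r$, so $ITT$ is not identified. If $n=2$ and $E_1$ is nonempty, then \eqref{eq:rank} holds for equation 1. However, $r_1$ is a strictly increasing function of $y_1$ alone and $\tilde r_1$ is a strictly increasing function of $y_2$ alone, so equation 1 is not identified.

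(b) Let $f^\circ$ be a smooth positive density on $\R$ that is constant on $[-2,2]$. Let $\kappa_j$ be the increasing smooth diffeomorphism of $\R$ that carries $f^\circ$ to the $j$th factor of $f$. Let $\chi$ be a smooth function that equals $\pi/4$ near $0$ and vanishes on $[1,\infty)$. Let $S(y)$ be obtained from $y$ by rotating its first two coordinates through the angle $\chi(|y|^2)$. Then $S$ is a smooth diffeomorphism that preserves $|y|$. In cylindrical coordinates it adds to the angle a function of the other coordinates, so it also preserves volume. Put
\[
r_j(y,z)=\kappa_j(y_j-z_j),\qquad\tilde r_j(y,z)=\kappa_j(S_j(y)-z_j),\qquad\tilde f=f.
\]
Both structures satisfy \eqref{eq:personal} and \eqref{eq:effect}. Their outcome densities are $\prod_jf^\circ(y_j-z_j)$ and $\prod_jf^\circ(S_j(y)-z_j)$. These agree for $|y|\ge1$ because $S(y)=y$. They agree for $|y|<1$ because all the arguments lie in $[-2,2]$. Near $y=0$, the function $\tilde r_1$ varies with $y_2$ and $r_1$ does not. Hence equation 1 is not identified.
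\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
Write $g(z)=(g_1(z_1),\dots,g_n(z_n))$, and let $\mathbf e_j$ be the $j$th coordinate vector.

\emph{Step 1: the generic set.} Fix $j$. Since $M^{n-1}\ge n+1$, we can choose $n+1$ distinct assignments $z$ with $z_j=0$. Let $x^0,\dots,x^n$ be the corresponding values of $g(z)$, which are distinct. Define
\[
F_\theta(w)=\bigl(\varphi_\theta(w-x^i)-\varphi_\theta(w-x^0)\bigr)_{i=1}^n,\qquad\Delta_\theta(w)=\det DF_\theta(w),
\]
and, where $\Delta_\theta(w)\ne0$,
\[
Q_\theta(w)=\bigl(\varphi_\theta(w-x^i)-\log|\Delta_\theta(w)|\bigr)_{i=0}^n\in\R^{n+1}.
\]
Fix $w\in\mathbb Q^n$. We claim that, for almost every $\theta$,
\begin{equation}\label{eq:unique}
\Delta_\theta(w)\ne0,\quad\text{and}\quad Q_\theta(w')\ne Q_\theta(w)\ \text{ whenever }w'\ne w\text{ and }\Delta_\theta(w')\ne0.
\end{equation}
By flexibility, $\theta\mapsto DF_\theta(w)$ is a $C^1$ submersion into the $n\times n$ matrices. The singular matrices form a null set, and so does their preimage. This proves the first statement.

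For the second, consider $\Phi(w',\theta)=Q_\theta(w')-Q_\theta(w)$ on the open set where $w'\ne w$ and $\Delta_\theta(w)\Delta_\theta(w')\ne0$. This map is $C^1$. It involves $\varphi_\theta$ and its gradient at no more than $2n+2$ points. By flexibility we can, to first order, keep all these gradients fixed and change the values by an arbitrary function $\delta$ on these points. The resulting change in $\Phi$ is
\[
\bigl(\delta(w'-x^i)-\delta(w-x^i)\bigr)_{i=0}^n.
\]
Suppose that $(\lambda_0,\dots,\lambda_n)$ is orthogonal to all such vectors. Then the signed measure with mass $\lambda_i$ at $w-x^i$ is invariant under translation by $w'-w\neq0$. A finitely supported measure with this property is zero, so all $\lambda_i$ vanish. Hence $\partial_\theta\Phi$ is surjective. Lemma \ref{lem:count}, with $n$ unknowns and $n+1$ equations, proves the claim.

From now on, fix $\theta$ such that \eqref{eq:unique} holds for all $j$ and all $w\in\mathbb Q^n$, and drop it from the notation. The excluded set of $\theta$ is null and does not depend on $h$.

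\emph{Step 2: proof of (a).} Let $(\tilde h,\tilde g,\tilde f)$ be an equivalent structure with error $\tilde U$, and put $\psi=\tilde h\circ h^{-1}$. Equivalence means that, for every $z$, the map $\psi$ carries the law of $U+g(z)$ to the law of $\tilde U+\tilde g(z)$. Fix a member $j$ and a level $\sigma$, and define the diffeomorphism
\[
S(w)=\psi^{-1}\bigl(\psi(w+g_j(\sigma)\mathbf e_j)-\tilde g_j(\sigma)\mathbf e_j\bigr).
\]
Because the encouragements are personalized, changing $z_j$ from $0$ to $\sigma$ adds $g_j(\sigma)\mathbf e_j$ to $g(z)$ and $\tilde g_j(\sigma)\mathbf e_j$ to $\tilde g(z)$, whatever the peers receive. So $S$ preserves the law of $U+g(z)$ for every $z$ with $z_j=0$. In particular,
\begin{equation}\label{eq:preserve}
\varphi(S(w)-x^i)+\log\lvert\det DS(w)\rvert=\varphi(w-x^i),\qquad i=0,\dots,n.
\end{equation}
Taking differences gives $F\circ S=F$, and differentiating gives $\Delta(S(w))\det DS(w)=\Delta(w)$. For $w\in\mathbb Q^n$ we have $\Delta(w)\ne0$, so $\Delta(S(w))\ne0$. Substituting for $\det DS(w)$ in \eqref{eq:preserve} gives $Q(S(w))=Q(w)$. By \eqref{eq:unique}, $S(w)=w$. By continuity, $S$ is the identity. Thus
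\begin{equation}\label{eq:shift}
\psi(w+g_j(\sigma)\mathbf e_j)=\psi(w)+\tilde g_j(\sigma)\mathbf e_j\qquad\text{for all }w,\ j,\ \sigma.
\end{equation}
Applying \eqref{eq:shift} to each coordinate in turn gives
\[
\tilde r(y,z)=\psi(h(y))-\tilde g(z)=\psi(h(y)-g(z))=\psi(r(y,z)).
\]
The rival is therefore a relabeling, and it has the same $ITT$.

\emph{Step 3: proof of (b).} Let $\Gamma_j$ be the set of $\tau\in\R$ for which $\psi(w+\tau\mathbf e_j)-\psi(w)$ is a multiple of $\mathbf e_j$ that does not depend on $w$. This is a closed subgroup of $\R$, and by \eqref{eq:shift} it contains the values of $g_j$. If $g_j$ is not arithmetic, then $\Gamma_j=\R$. The multiple is then a continuous additive function of $\tau$, so it equals $\beta_j\tau$ for some $\beta_j$. If no $g_j$ is arithmetic, it follows that $\psi_j(w)=\beta_jw_j+\psi_j(0)$ for all $j$, with $\beta_j\ne0$ because $\psi$ is injective. Hence $\tilde h_j=\beta_jh_j+\psi_j(0)$, and \eqref{eq:shift} gives $\tilde g_j=\beta_jg_j$.

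Conversely, suppose that the values of $g_j$ are integer multiples of $\gamma>0$. Take $i\ne j$ and
\[
\psi(w)=w+\sin(2\pi w_j/\gamma)\,\mathbf e_i.
\]
This is a smooth diffeomorphism, and it satisfies $\psi(w-g(z))=\psi(w)-g(z)$ for every $z$. The relabeling $\psi\circ r$ therefore has the form \eqref{eq:index}, with $\tilde h=\psi\circ h$ and $\tilde g=g$. Its $i$th equation is $r_i+\sin(2\pi r_j/\gamma)$, which is not a function of $r_i$. So equation $i$ is not identified, whatever $M$ and the error density are.
\end{proof}

\end{document}
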